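\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tP}{\widetilde P}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Blow-up under the null condition]{Small data blow-up for quasilinear wave equations with the null condition on a cylinder}
\author{Claude}
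\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scalar quasilinear wave equations on $\R\times\T^d$ which satisfy the null condition to every order. On Euclidean space of any dimension, such equations have global solutions for small localized data. We prove that this generically fails on the cylinder. If an explicit polynomial in the coefficients of the quadratic and cubic terms does not vanish, then there are smooth compactly supported data, arbitrarily small in the Schwartz topology, whose solutions break down in finite time. The singularity comes from waves which are trapped at a critical layer inside a small plane wave.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem for the quasilinear wave equation on the cylinder $\R\times\T^d$, $d\ge1$:
\begin{equation}\label{eq}
g^{\al\beta}(\pa\phi)\pa_\al\pa_\beta\phi=0,\qquad (\phi,\pa_t\phi)|_{t=0}=(\phi_0,\phi_1).
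\end{equation}
Here $\phi(t,x,y)$ is a real function, $x\in\R$, $y\in\T^d=(\R/2\pi\mathbb Z)^d$, and the symmetric matrix $g(p)$ is real analytic near $p=0$, with $g(0)=m=\mathrm{diag}(1,-1,\dots,-1)$. We assume the null condition to every order:
\begin{equation}\label{null}
g^{\al\beta}(\xi)\xi_\al\xi_\beta=0\quad\text{for all small $\xi$ with }m^{\al\beta}\xi_\al\xi_\beta=0 .
\end{equation}
Equivalently, all small plane waves of the linear wave equation solve \eqref{eq}.

On $\R^n$, small localized data give global solutions of \eqref{eq}. This is due to Klainerman \cite{K1} for $n\ge4$, to Christodoulou \cite{C1} and Klainerman \cite{K2} for $n=3$, and to Alinhac \cite{A2} for $n=2$. See \cite{HY} for two-dimensional data without compact support. These theorems need \eqref{null} at most for the quadratic and cubic terms. For $n=1$ there is no decay, but waves moving in opposite directions separate. Luli, Yang and Yu \cite{LYY} used this to prove global existence for semilinear equations, and Zha \cite{Z} treated the quasilinear case.

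Kaluza--Klein theory and the study of waveguides lead to the same question on product spaces. Huneau and Stingo \cite{HS} proved global existence for a quasilinear system with null forms on $\R^3\times\T$. Hou, Tao and Yin \cite{HTY1,HTY2,HTY3} went down to $\R^2\times\T$, where they treated the null form $Q_0$ and the forms $Q_{\al\beta}$ in the noncompact variables. To our knowledge, the case of one noncompact direction has remained open. In this case the solution contains plane waves which do not decay, together with infinitely many Klein--Gordon modes which decay only like $t^{-1/2}$.

The stability of plane waves has been studied in Minkowski space. For the membrane equation they are stable, by Abbrescia and Wong \cite{AW} and Liu and Zhou \cite{LZ}. The work closest to ours is that of Anderson and Zbarsky \cite{AZ} on semilinear systems. They found a condition for stability, proved linear growth of size $e^{c\sqrt t}$ in generic cases where it fails, and obtained blow-up for a special system. Their instability needs an antisymmetric null form which couples two different unknowns. Such a term does not occur in a scalar equation.

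Our aim is to show that the null condition does not give global existence on $\R\times\T^d$, already for a generic scalar equation. Write $g=m+g_1+g_2+\cdots$, with $g_k$ homogeneous of degree $k$. By \eqref{null}, there is a linear form $\ell$ such that $g_1^{\al\beta}(\xi)\xi_\al\xi_\beta=\ell(\xi)m^{\al\beta}\xi_\al\xi_\beta$. For the two null covectors $\omega=dt\mp dx$ along the axis, we put
\begin{equation}\label{Gamma}
\Gamma_j(\omega)=\big(g_2^{\al\beta}(\omega)-\ell(\omega)g_1^{\al\beta}(\omega)\big)\,\omega_\al\,(dy_j)_\beta,\qquad 1\le j\le d .
\end{equation}
We prove in Theorem \ref{main} that {\it if one of these numbers is nonzero, then there are arbitrarily small data in $C_c^\infty$ for which \eqref{eq} has no global $C^2$ solution.} For example, let $Q_0(f,h)=m^{\al\beta}\pa_\al f\pa_\beta h$ and $Q_{xy}(f,h)=f_xh_{y_1}-f_{y_1}h_x$. Then $\Gamma_1(dt-dx)=\frac12$ for each of the equations
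\begin{equation}\label{examples}
\Box\phi=Q_0(\phi,\phi_t)+Q_{xy}(\phi,\phi_t),\qquad \Box\phi=\phi_t\,Q_{xy}(\phi,\phi_t).
\end{equation}

Let us explain the mechanism formally for $d=1$. Put $u=\frac{t-x}2$, $v=\frac{t+x}2$, and consider a plane wave $F(u)$, with $U=F'(u)$. The hypersurfaces $u=\mathrm{const}$ are characteristic, and their generators $\pa_v+h(U)\pa_y$ turn around the cylinder at a rate which depends on $u$. The linearized equation has approximate solutions
\[
A(U)\,v^{\gamma(U)-2}\cos\big(y-h(U)v-\beta(U)\log v\big),
\]
which never leave the plane wave. Their second derivatives in $u$ have size $v^{\gamma}$, and $\Gamma\ne0$ allows us to arrange $0<\gamma<1$. Internal gravity waves behave in a similar way near a critical layer of a shear flow \cite{BB}; see \cite{BBCD} for a nonlinear growth result in that setting.

The difficulty is to pass from this slow growth to an actual singularity. A perturbation of size $\e$ must be followed for a time of order $\e^{-1/\gamma}$, while the energy estimate around the plane wave loses a factor $e^{C\sqrt t}$. The proof has the following ingredients.
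\begin{itemize}
\item A Legendre transform in $u$, which turns the singularity into a zero of the smooth function $1/\phi_{uu}$. Unfolding a singularity by a change of variables is the idea behind the blow-up theories of Alinhac \cite{A1} and Christodoulou \cite{C2}. Here it makes the problem weakly nonlinear up to the breaking time.
\item An approximate solution with error $\exp(-cv^{3/5})$. We truncate a divergent iteration in a Gevrey class at an order depending on $v$, as is done for Gevrey symbols \cite{BK}. It is essential that $3/5>1/2$.
\item An energy estimate which loses only $\exp(C\sqrt v\log v)$, up to a polynomially small distance from the singularity. It relies on the fact that the dangerous interactions involve waves crossing the plane wave transversally. The weight is a version of Alinhac's ghost weight \cite{A2} whose strength grows like $\sqrt v$, the scale found in \cite{AZ}.
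\item A construction of the remainder backward in time, as in Merle \cite{M}. The error made at time $t$ then has to beat only the loss between $t$ and the initial time.
\end{itemize}

Two questions are not answered here. All the $\Gamma_j$ vanish for Euler--Lagrange equations satisfying \eqref{null}, so our result says nothing about membranes. Also, our data are small with the weight $e^{|x|^{1/2}}$, but their supports are not uniformly bounded. We do not know whether the support can be fixed in advance.

\section{The Gevrey norms and partial Legendre transform}

\subsection{Gevrey norms}

Let $I=[U_-,U_+]$ and $0<r_0\le1$. For a smooth function $f(U,s,\theta)$ with $U\in I$, $\theta\in\T$, and for $r_0/2\le r\le r_0$, we set
\[
\|f\|_r(s)=\sum_{\al\in\mathbb N^3}\frac{r^{|\al|}}{(\al!)^{9/8}}\sup_{U,\theta}\big|\pa^\al_{U,s,\theta}f(U,s,\theta)\big| .
\]
This is a function of $s$. It is finite for analytic functions of $U$, and for functions of $U$ in a Gevrey class of index less than $9/8$. We write $\av f$ for the mean in $\theta$ and $f_{\ne}=f-\av f$. The primitive of $f_{\ne}$ with mean zero is denoted by $\pa_\theta^{-1}f_{\ne}$.

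\begin{lemma}\label{gevrey}
The following statements hold for each $s$, with constants independent of $s,r,r'$.

(1) $\|f_1f_2\|_r\le\|f_1\|_r\|f_2\|_r$, and $\|\pa f\|_{r'}\le C(r-r')^{-9/8}\|f\|_r$ for $r'<r$.

(2) The norms of $\av f$, $\pa_\theta^{-1}f_{\ne}$ and $\int_{U_-}^Uf\,dU'$ are at most $C\|f\|_r$.

(3) Let $\Theta(U,\zeta,Z)$ be analytic near $I\times\{0\}\times\{0\}$ and vanish to second order at $Z=0$. If $\zeta,Z,Z'$ are functions with sufficiently small norms, then
\[
\|\Theta(U,\zeta,Z)-\Theta(U,\zeta,Z')\|_r\le C(\|Z\|_r+\|Z'\|_r)\|Z-Z'\|_r .
\]
\end{lemma}

\begin{proof}
The product estimate follows from the Leibniz rule and $\binom\al\beta\le\binom\al\beta^{9/8}$. The derivative estimate follows from $(j+1)^{9/8}(r'/r)^j\le C(r-r')^{-9/8}$. Part (2) is immediate from the definition. For (3), expand $\Theta$ in powers of $(\zeta,Z)$. By the Cauchy estimates, the coefficient of a monomial of degree $j$ is a function of $U$ with norm at most $C^{j+1}$. It remains to apply (1) to each monomial.
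\end{proof}

\subsection{Partial Legendre transform}

From now on $d=1$, except in Theorem \ref{main}. We use the coordinates
\[
u=\frac{t-x}2,\qquad v=\frac{t+x}2,\qquad\text{so that}\quad t=u+v,\quad\Box=\pa_u\pa_v-\pa_y^2 .
\]
The indices $a,b$ take the values $v,y$, and $\bp=(\pa_v,\pa_y)$. Dividing the equation by $2g^{uv}$, we assume that $2g^{uv}\equiv1$ near $p=0$. This preserves \eqref{null}. We fix $\eta_0>0$ so that $g$ is analytic and $|g^{\al\beta}-m^{\al\beta}|\le\frac1{100}$ for $|p|\le4\eta_0$. By \eqref{null},
\begin{equation}\label{guu}
g^{uu}(U,0,0)=0 ,
\end{equation}
where $p=(p_u,p_v,p_y)$. We introduce
\begin{equation}\label{hn}
h(U)=2g^{uy}(U,0,0),\quad n_a(U)=\frac{\pa g^{uu}}{\pa p_a}(U,0,0),\quad \gamma=1+\frac{n_y-hn_v}{h'} ,
\end{equation}
where $\gamma$ is defined on the set $h'\ne0$.

Let $P(U,v,y)$ be smooth, and let $U(u,v,y)$ be a smooth root of $P_U=u$. The function $\phi=uU-P$ satisfies $\phi_u=U$, $\phi_a=-P_a$ and
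\begin{equation}\label{leg}
\phi_{uu}=\frac1{P_{UU}},\qquad\phi_{ua}=-\frac{P_{Ua}}{P_{UU}},\qquad\phi_{ab}=-P_{ab}+\frac{P_{Ua}P_{Ub}}{P_{UU}} .
\end{equation}
Therefore $g^{\al\beta}(\pa\phi)\pa_\al\pa_\beta\phi=\cE[P]/P_{UU}$, where
\begin{equation}\label{E}
\cE[P]=g^{uu}-2g^{ua}P_{Ua}+g^{ab}\big(P_{Ua}P_{Ub}-P_{UU}P_{ab}\big)
\end{equation}
and $g$ is evaluated at $(U,-P_v,-P_y)$. The expression $\cE[P]$ remains regular where $P_{UU}=0$.

\section{Breaking of plane waves}

\subsection{Main result}

We measure the data in the norms
\[
\|f\|_{X^N}=\sum_{|\al|\le N}\big\|e^{|x|^{1/2}}\pa_{x,y}^\al f\big\|_{L^2}.
\]

\begin{theorem}\label{main}
Let $d\ge1$, and assume \eqref{null}. Suppose that $\Gamma_j(\omega)\neq0$ for some $j$ and some $\omega=dt\mp dx$. Then for every $N$ and every $\eta>0$ there exist $\phi_0,\phi_1\in C_c^\infty(\R\times\T^d)$ and $T<\infty$ such that
\[
\|\phi_0\|_{X^N}+\|\phi_1\|_{X^N}\le\eta
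\]
and \eqref{eq} has no $C^2$ solution on $[0,T]\times\R\times\T^d$.
\end{theorem}

This is a consequence of the following statement about a fixed plane wave.

\begin{theorem}\label{plane}
Let $d=1$, and assume \eqref{guu}. Let $F\in C_c^\infty(\R)$ satisfy $|F'|\le\eta_0$. Suppose that $F$ is analytic near a point $u_0$ and that, with $U_0=F'(u_0)$,
\[
F''(u_0)>0,\qquad h'(U_0)\ne0,\qquad 0<\gamma_0:=\gamma(U_0)<1 .
\]
Then for every $N$ there is a constant $C$ with the following property. For all sufficiently small $\e>0$ there exist $\psi_0,\psi_1\in C_c^\infty(\R\times\T)$, with $\|\psi_0\|_{X^N}+\|\psi_1\|_{X^N}\le C\e$, such that \eqref{eq} with the data
\[
(\phi_0,\phi_1)=\big(F(u),\pa_tF(u)\big)\big|_{t=0}+(\psi_0,\psi_1)
\]
has no $C^2$ solution on $[0,C\e^{-1/\gamma_0}]\times\R\times\T$.
\end{theorem}

\begin{remark}
For a purely quadratic nonlinearity, $\Gamma_j(\omega)$ is a product of two linear functions of $g_1$. By \eqref{examples}, neither vanishes identically. Hence Theorem \ref{main} applies to all quadratic null forms outside a union of two hyperplanes.
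\end{remark}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{plane}]
First let $d=1$. After a reflection in $x$, we have $\Gamma:=\Gamma_1(du)\ne0$. Multiplication of $g$ by a scalar function $1+k_1+k_2+\cdots$ replaces $g_1,g_2,\ell$ by $g_1+k_1m$, $g_2+k_1g_1+k_2m$, $\ell+k_1$. Since $m^{uy}=0$, this does not change $\Gamma$. So we may compute $\Gamma$ after the normalization $2g^{uv}=1$.

We differentiate \eqref{null} along the null covectors $U(1,\zeta^2,\zeta)$ at $\zeta=0$, and get $Un_y+h=0$. The coefficient of $\xi_u^2\xi_v$ in the definition of $\ell$ gives $\ell(du)=n_v(0)$. Thus, if $h=h_1U+h_2U^2+O(U^3)$, then $2\Gamma=h_2-h_1n_v(0)$ and
\[
\gamma=\frac{h'-h/U-hn_v}{h'}=\frac{2\Gamma U+O(U^2)}{h_1+2h_2U+O(U^2)} .
\]
If $h_1\ne0$, then $0<\gamma<1$ for all small $U\ne0$ of one sign. If $h_1=0$, then $h_2=2\Gamma$ and $\gamma\to\frac12$ as $U\to0$. In both cases there are arbitrarily small $U_0\ne0$ with $h'(U_0)\ne0$ and $0<\gamma(U_0)<1$. Let $F$ be the product of $U_0u+\frac12|U_0|u^2$ and a fixed cut-off function equal to one near $u_0=0$. Its Cauchy data are $O(|U_0|)$ in $X^N$. We choose $U_0$ small, and then apply Theorem \ref{plane} with $\e$ small.

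For $d>1$, we take data depending only on $(x,y_j)$. The restricted equation satisfies \eqref{null} and has the same $\Gamma_j$. In the proof of Theorem \ref{plane}, a hypothetical solution is only compared with solutions constructed by us, by means of Lemma \ref{unique}. For $U_0$ small, the same comparisons hold on the product of each region with $\T^{d-1}$.
\end{proof}

The rest of the paper proves Theorem \ref{plane}. Let us fix the parameters. Put
\[
\lambda=2-\gamma,\qquad\lambda_0=2-\gamma_0,\qquad\kappa=\tfrac1{100}\min(\gamma_0,1-\gamma_0).
\]
Near $U_0$, define $\bar P(U)=uU-F(u)$, where $U=F'(u)$ and $u$ is near $u_0$. Set $\bar\mu=\bar P''$. We take an interval $I=[U_-,U_+]$ centered at $U_0$ and a radius $r_0$ so small that $\bar P$ is analytic near $I$ and
\[
h'\ne0,\quad\bar\mu>0\quad\text{on }I,\qquad\|\gamma-\gamma_0\|_{r_0}\le\kappa .
\]
We fix $A\in C_c^\infty((U_-,U_+))$ with $0\le A\le1$, $A(U_0)=1$ and $\|A\|_{r_0}<\infty$. Let $u_\pm=\bar P'(U_\pm)$, and choose
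\[
\max\bar P'(\mathrm{supp}\,A)<u_1<u_2<u_3<u_+ .
\]
Let $\chi$ be a smooth function with $0\le\chi\le1$, $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

We work in $v\ge v_0$, where $v_0$ is large and independent of $N$ and $\e$. The parameter $\e$ is chosen last. Positive constants $c,C$ never depend on $\e$. A constant $C$ may depend on the number of derivatives being estimated. In this section, the constants are also independent of $v_0$.

\subsection{Formulation in sheared coordinates}

Put
\[
\beta(U)=-\frac{\bar\mu}{h'}\,\big(g^{yy}-2hg^{vy}+h^2g^{vv}\big)(U,0,0).
\]
We look for $P=\bar P+\Pi$, where
\[
\Pi(U,v,y)=W(U,s,\theta),\qquad s=\log v,\qquad\theta=y-h(U)v-\beta(U)s .
\]
Subscripts on $P$ and $\Pi$ always refer to the coordinates $(U,v,y)$. The derivatives of $W$, and the vector fields $\pa_s,\pa_\theta$, refer to $(U,s,\theta)$. In the latter coordinates we define
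\[
S=\pa_s-\beta\pa_\theta,\qquad D=\pa_U-\beta's\,\pa_\theta,
\]
\[
\cZ W=\big(W_\theta,\ SW,\ W_{\theta\theta},\ SW_\theta,\ S^2W,\ DW_\theta,\ SDW,\ D^2W\big).
\]

\begin{lemma}\label{structure}
We have
\begin{equation}\label{EW}
\begin{split}
\cE[\bar P+\Pi]={}&h'(\pa_s+\lambda)W_\theta-v^{-1}\big(SDW+n_vSW+c_1SW_\theta\big)\\
&-v^{-2}c_2(S^2-S)W+v\,\pa_\theta\big(B(U,W_\theta)\big)+\cQ(U,v^{-1},\cZ W).
\end{split}
\end{equation}
Here $c_1(U)$, $c_2(U)$, $B$ and $\cQ$ are analytic for $U\in I$ and the other arguments near zero. The functions $B$ and $\cQ$ vanish to second order at $W_\theta=0$ and at $\cZ W=0$ respectively.
\end{lemma}

\begin{proof}
We write $\cQ$ for any term of the last type in \eqref{EW}. Let $L=\pa_v+h\pa_y$. In the new coordinates $\pa_y=\pa_\theta$ and $L=v^{-1}S$, and the old derivative in $U$ is $D-h'v\pa_\theta$. Hence
\begin{gather}
\Pi_{yy}=W_{\theta\theta},\qquad L\Pi_y=v^{-1}SW_\theta,\qquad L^2\Pi=v^{-2}(S^2-S)W,\notag\\
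\Pi_{Uy}=-h'vW_{\theta\theta}+DW_\theta,\qquad L\Pi_U=-h'(S+1)W_\theta+v^{-1}SDW,\notag\\
\Pi_{UU}=h'^2v^2W_{\theta\theta}-v(2h'DW_\theta+h''W_\theta)+D^2W.\label{PUU}
\end{gather}
The argument of $g$ is $(U,hW_\theta-v^{-1}SW,-W_\theta)$. By \eqref{E},
\[
\cE=g^{uu}-L\Pi_U-(2g^{uy}-h)\Pi_{Uy}-\bar\mu g^{ab}\Pi_{ab}+g^{ab}M_{ab},
\]
where $M_{ab}=\Pi_{Ua}\Pi_{Ub}-\Pi_{UU}\Pi_{ab}$. We use \eqref{guu}, \eqref{hn}, the definition of $\beta$ and $\pa_v=L-h\pa_y$ to get
\begin{align*}
g^{uu}&=-(\gamma-1)h'W_\theta-v^{-1}n_vSW+\cQ,\\
-\bar\mu g^{ab}\Pi_{ab}&=h'\beta W_{\theta\theta}-v^{-1}c_1SW_\theta-v^{-2}c_2(S^2-S)W+\cQ .
\end{align*}
Together with $-L\Pi_U$, these give the linear terms in \eqref{EW}.

In the frame $(L,\pa_y)$, the terms of order $v^2$ in $M$ cancel:
\[
M_{yy}=vh''W_\theta W_{\theta\theta}+\cQ,\qquad M_{Ly}=vh'^2W_\theta W_{\theta\theta}+\cQ,\qquad M_{LL}=\cQ .
\]
In $g^{ab}M_{ab}$ and $(2g^{uy}-h)\Pi_{Uy}$, we may replace the argument of $g$ by $(U,hW_\theta,-W_\theta)$ at the cost of a term $\cQ$. Both expressions then have the form $v\,k(U,W_\theta)W_\theta W_{\theta\theta}+\cQ$ with $k$ analytic. This is the form $v\pa_\theta B+\cQ$.
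\end{proof}

The only nonlinear term with a factor $v$ has mean zero. We can therefore multiply the mean of \eqref{EW} by $v$, and write
\begin{equation}\label{LN}
\cE_{\ne}-v\av\cE=\cL W-\cN(W),
\end{equation}
where
\begin{align*}
\cL W={}&h'(\pa_s+\lambda)W_\theta+(\pa_U+n_v)\pa_s\av W,\\
\cN(W)={}&\big[v^{-1}(SDW+n_vSW+c_1SW_\theta)+v^{-2}c_2(S^2-S)W-v\pa_\theta B-\cQ\big]_{\ne}\\
&-v^{-1}c_2\av{(S^2-S)W}+v\av\cQ .
\end{align*}
Note that $\|v^{\pm1}\|_r\le Cv^{\pm1}$. If $\|\cZ W\|_r$ and $\|\cZ W'\|_r$ are small, Lemma \ref{gevrey} gives
\begin{equation}\label{lip}
\|\cN(W)-\cN(W')\|_r\le C\big(v^{-1}+v\|\cZ W\|_r+v\|\cZ W'\|_r\big)\|\cZ(W-W')\|_r .
\end{equation}
A right inverse of $\cL$ is given by
\begin{align*}
\cL^{-1}f={}&-\frac1{h'}\int_0^\infty e^{\lambda\xi}\,\pa_\theta^{-1}f_{\ne}(U,s+\xi,\theta)\,d\xi\\
&-\int_0^\infty\!\!\int_{U_-}^Ue^{-\int_{U'}^Un_v}\av f(U',s+\xi)\,dU'd\xi .
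\end{align*}
Since $\|e^{\lambda\xi}\|_r\le e^{(\lambda_0+\kappa)\xi}$, it satisfies
\begin{equation}\label{inverse}
\|\cL^{-1}f\|_r(s)\le C\int_0^\infty e^{(\lambda_0+\kappa)\xi}\|f\|_r(s+\xi)\,d\xi .
\end{equation}

\subsection{Gevrey estimates for the approximate solution}

For $0<\e\le1$, we define
\[
W_0=0,\qquad W_1=\e A(U)v^{-\lambda(U)}\cos\theta,\qquad W_{k+1}=W_1+\cL^{-1}\cN(W_k).
\]
We have $\cL W_1=0$, and all the $W_k$ vanish for $U\le\min\mathrm{supp}\,A$. Let $\Delta_k=W_k-W_{k-1}$ and
\[
w(v)=\e v^{-\lambda_0+\kappa},\qquad\sigma(v)=v^\kappa\big(v^{-1}+vw(v)\big).
\]
Both functions are decreasing.

\begin{proposition}\label{iteration}
There is a constant $C_1$ such that $W_k$ is well defined for $v$ in the half-line $H_k=\{v\ge v_0:\ C_1k^{3/2}\sigma(v)\le\frac12\}$. On $H_k$ we have, with $C$ independent of $k$,
\[
\|W_k\|_{r_0/2}\le Cw,\qquad\|\cE[\bar P+W_k]\|_{r_0/2}\le Ck^{5/2}2^{-k}w,
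\]
and $\|\Delta_k\|_{r_0/2}\le C2^{-k}w\sigma$ if $k\ge2$.
\end{proposition}

\begin{proof}
Let $r_k=\frac12(1+k^{-1/9})r_0$ for $k\ge1$. Then $r_k-r_{k+1}\ge ck^{-10/9}$, and Lemma \ref{gevrey} gives
\begin{equation}\label{Zloss}
\|\cZ f\|_{r_{k+1}}\le Cs^2k^{5/2}\|f\|_{r_k} .
\end{equation}
We prove by induction that
\begin{equation}\label{ind}
\|\Delta_k\|_{r_k}\le C_0w\prod_{i=1}^{k-1}\big(C_1i^{3/2}\sigma\big)\quad\text{on }H_k .
\end{equation}
For $k=1$, this follows from $\|e^{(\gamma-\gamma_0)s}\|_{r_0}\le e^{\kappa(s+1)}$, and it fixes $C_0$.

Assume \eqref{ind} up to the index $k$. On $H_k$, each factor in the product is at most $\frac12$. By \eqref{Zloss},
\[
\|\cZ W_k\|_{r_{k+1}}+\|\cZ W_{k-1}\|_{r_{k+1}}\le Cs^2w\sum_{i\le k}i^{5/2}2^{-i}\le Cs^2w .
\]
This is small, because $w\le v^{-1}$ and $v_0$ is large. We infer from \eqref{lip}, \eqref{Zloss} and $s^4\le Cv^\kappa$ that
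\begin{equation}\label{Ndiff}
\|\cN(W_k)-\cN(W_{k-1})\|_{r_{k+1}}\le Ck^{5/2}\sigma\|\Delta_k\|_{r_k} .
\end{equation}
Put $\vartheta=1-\gamma_0-2\kappa\ge4\kappa$. Then $w(ve^\xi)=e^{(\kappa-\lambda_0)\xi}w(v)$ and $\sigma(ve^\xi)\le e^{-\vartheta\xi}\sigma(v)$. When we insert \eqref{ind} and \eqref{Ndiff} into \eqref{inverse}, the integral in $\xi$ is bounded by
\[
\int_0^\infty e^{(2\kappa-k\vartheta)\xi}d\xi\le\frac2{k\vartheta}.
\]
Thus $\|\Delta_{k+1}\|_{r_{k+1}}$ is at most $Ck^{3/2}\sigma$ times the right-hand side of \eqref{ind}. The constant $C$ does not depend on $k$ or $C_1$, so the choice $C_1=C$ closes the induction.

The bounds for $W_k$ and $\Delta_k$ follow from \eqref{ind}. The bound for $\cE$ follows from \eqref{LN}, \eqref{Ndiff} and $\cL W_k-\cN(W_k)=\cN(W_{k-1})-\cN(W_k)$.
\end{proof}

We now restrict ourselves to
\[
\Omega=\big\{(U,v,y):\ U\in I,\ v_0\le v\le\e^{-1/(\gamma_0-\kappa)},\ y\in\T\big\}.
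\]
There $w\le v^{2\kappa-2}$ and $\sigma\le2v^{3\kappa-1}$. Since $3\kappa<\frac1{10}$ and $v_0$ is large, we have $v\in H_k$ for all $k\le2v^{3/5}$. So we can define
\[
W=\sum_{k\ge1}\chi\big(kv^{-3/5}\big)\Delta_k,\qquad P=\bar P+\Pi\quad\text{with }\Pi(U,v,y)=W(U,s,\theta).
\]
At a given point, take $k=\lfloor v^{3/5}\rfloor$. By Proposition \ref{iteration}, each derivative of $W-W_k$ is $O(2^{-k}w)$ at that point. We obtain on $\Omega$, for all $j$ and $\al$,
\begin{gather}
|\pa^\al_{U,s,\theta}W|\le Cw,\qquad|\pa^\al_{U,s,\theta}(W-W_1)|\le Cv^{5\kappa-3},\label{West}\\
|\pa_U^j\bp^\al\Pi|\le Cv^jw\le Cv^{j+2\kappa-2},\qquad|\pa^\al_{U,v,y}\cE[P]|\le C\e\exp(-cv^{3/5}).\label{Pest}
\end{gather}

\subsection{The first singular point}

Let $\mu=P_{UU}$. By \eqref{PUU} and \eqref{West},
\begin{equation}\label{mu}
\mu=\bar\mu-\e Ah'^2v^{\gamma(U)}\cos\theta+O(v^{-1/2}),
\end{equation}
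and each derivative of the remainder in $(U,s,\theta)$ is also $O(v^{-1/2})$. In particular,
\begin{equation}\label{mus}
\pa_s\mu=\gamma(\mu-\bar\mu)+O(v^{-1/2}),\qquad\pa_\theta^2\mu=\bar\mu-\mu+O(v^{-1/2}).
\end{equation}

We order the zeros of $\mu$ by the time function
\[
\tau(u,v)=\sqrt v\,q(u),\qquad q(u)=2+\arctan u>\tfrac25 .
\]
On $\Omega$, $\tau$ means $\tau(P_U,v)$. Since $|\pa_sP_U|\le Cv^{2\kappa-1}$, we have
\begin{equation}\label{taus}
\tau/4\le\pa_s\tau\le\tau\quad\text{on }\Omega .
\end{equation}
Taking $U=U_0$ and $\theta=0$ in \eqref{mu}, we find for small $\e$ a point of $\Omega$ with $\mu\le0$ and $v\le C\e^{-1/\gamma_0}$. Let $z_*=(U_*,V,y_*)$ minimize $\tau$ on the compact set $\{\mu\le0\}$. We put
\[
\tau_*=\tau(z_*),\qquad u_*=P_U(z_*),\qquad\rho=V^{-4},\qquad\delta=V^{-30}.
\]
Then $\tau_*\sim\sqrt V$. By \eqref{mu} and minimality,
\begin{equation}\label{V}
U_*\in\mathrm{supp}\,A,\qquad c\,\e^{-1/(\gamma_0+\kappa)}\le V\le C\e^{-1/\gamma_0}.
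\end{equation}
Hence $z_*$ is an interior point of $\Omega$, $\e\ge c/V$, and $V\to\infty$ as $\e\to0$.

\begin{lemma}\label{first}
For $\e$ small, we have $\mu(z_*)=0$ and
\begin{gather}
\mu\ge c(1-\tau/\tau_*)\quad\text{on }\Omega\cap\{\tau\le\tau_*\},\label{mulow}\\
\pm\big(P_U(U_*\pm\rho,V,y_*)-u_*\big)\ge2\rho^3 .\label{gap}
\end{gather}
\end{lemma}

\begin{proof}
By definition, $\mu>0$ where $\tau<\tau_*$. Together with \eqref{taus}, this gives $\mu\ge0$ where $\tau\le\tau_*$, and $\mu(z_*)=0$.

Let $\mu_0=\frac12\min_I\bar\mu$. It is enough to prove \eqref{mulow} at a point $z$ with $\mu(z)\le\mu_0$. By \eqref{mus}, we have $\pa_s\mu\le-c$ wherever $\mu\le\mu_0$. Thus the integral curve of $\pa_s$ from $z$ reaches a zero of $\mu$ after an increment of $s$ at most $C\mu(z)$. It stays in $\Omega$ by \eqref{V}. From \eqref{taus} we get
\[
\tau_*\le e^{C\mu(z)}\tau(z)\le(1+C\mu(z))\tau(z),
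\]
which implies \eqref{mulow}.

At $z_*$, both $\pa_s\mu$ and $\pa_s\tau$ are nonzero, and $\tau$ is minimal on $\{\mu=0\}$. So $d\mu$ is a multiple of $d\tau$ there. In the coordinates $(U,v,y)$, the derivative of $\tau$ in $U$ is $\sqrt v\,q'\mu$, which vanishes at $z_*$. Hence $P_{UUU}(z_*)=0$. By \eqref{mus} and \eqref{West},
\[
P_{UUUU}(z_*)=(D-h'v\pa_\theta)^2\mu=h'^2V^2\bar\mu+O(V^{3/2})\ge cV^2 .
\]
Since $|\pa_U^5P|\le CV^4$, Taylor's formula gives \eqref{gap}.
\end{proof}

Near $z_*$ we need an exact solution. The following lemma is proved in the Appendix.

\begin{lemma}\label{CK}
For $\e$ small, there is a smooth function $\tP$ on $\Omega$ such that $\tP=P$ for $|z-z_*|\ge4\rho$, $\cE[\tP]=0$ for $|z-z_*|\le2\rho$, and
\[
|\pa^\al(\tP-P)|\le C\exp(-cV^{3/5})\quad\text{for all }\al .
\]
Here $z=(U,v,y)$.
\end{lemma}

Since $\e\ge c/V$, the bounds \eqref{Pest} remain true for $\tP$.

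\section{Blow-up of the exact solution}

\subsection{The approximate solution in physical variables}

Let $\nu=1-\tau/\tau_*$, and consider the region
\[
\mathcal O=\{(u,v,y):\ v\ge v_0,\ u\le u_3,\ \tau\le\tau_*-\delta/2\}.
\]
At a point of $\mathcal O$ with $u\ge u_-$, the equation $\tP_U(U,v,y)=u$ has a root in $I$, because $\tP_U=u_-$ at $U_-$ and $\tP_U>u_3$ at $U_+$. By \eqref{mulow} and Lemma \ref{CK}, every root satisfies $\tP_{UU}\ge c\nu>0$. The root is therefore unique and smooth, and we set $\Phi=uU-\tP$. Near $u=u_-$ we have $\Phi=F(u)$, and we put $\Phi=F(u)$ for $u\le u_-$.

Let $R=g^{\al\beta}(\pa\Phi)\pa_\al\pa_\beta\Phi$. It follows from \eqref{leg} and \eqref{Pest} that, on $\mathcal O$,
\begin{gather}
|\Phi_u|\le\eta_0,\quad|\bp\Phi|\le v^{-7/4},\quad|\pa^2\Phi|\le C\nu^{-1},\quad|\pa\bp\Phi|\le Cv^{-1/2}\nu^{-1},\label{Phi1}\\
|\pa^\al\pa\Phi|\le C(v/\nu)^C,\qquad|\pa^\al R|\le C\e(v/\nu)^C\exp(-cv^{3/5}).\label{Phi2}
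\end{gather}
Also, $R=0$ for $u\le u_-$. We fix $u_\flat\le u_-$ such that $F=0$ on $(-\infty,u_\flat]$, and write $\Sigma=\{u\ge u_\flat\}$.

Let $t_0=2v_0$ and $\tilde u=u-v^{-1/2}$. We define the compact subsets of $\mathcal O$
\begin{align*}
\cD&=\{t\ge t_0,\ v\ge v_0,\ \tilde u\le u_2,\ \tau\le\tau_*-\delta\},\\
\cD'&=\{t\ge t_0,\ v\ge v_0,\ \tilde u\le u_1,\ \tau\le\tau_*-2\delta\}.
\end{align*}
On $\cD$ we have $v>v_0$, $|u|\le v$ and $t\le2v$. The function
\[
\chi_\cD=\chi\Big(3+\frac{\tau-\tau_*}\delta\Big)\,\chi\Big(1+\frac{\tilde u-u_1}{u_2-u_1}\Big)
\]
equals one on $\cD'$. We extend it by zero outside $\cD$, which gives a smooth function on $\{t\ge t_0\}$.

Our weight is
\[
\Lambda=-\tau_*\log(1-\tau/\tau_*),\qquad d\Lambda=\nu^{-1}d\tau .
\]
It satisfies $\Lambda\ge\tau\ge\frac25\sqrt v$ and $e^\Lambda=\nu^{-\tau_*}$. Hence, for any fixed $M$ and all small $\e$,
\begin{equation}\label{absorb}
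(v/\nu)^M\le Ce^\Lambda\quad\text{on }\cD .
\end{equation}
On the other hand, $\Lambda\le C\sqrt v\log v$ on $\cD$. Indeed, $\Lambda\le2\tau$ if $\tau\le\tau_*/2$, and otherwise $v\sim V$ and $\Lambda\le\tau_*\log(\tau_*/\delta)$. Since $|\pa^\al\chi_\cD|\le C(v/\nu)^C$, we deduce from \eqref{Phi2} that
\begin{equation}\label{source}
e^{M\Lambda}|\pa^\al(\chi_\cD R)|\le C\e\quad\text{for any fixed }M,\al .
\end{equation}

For a symmetric matrix field $G$, we use the energy current
\[
\cJ^\al[f]=2G^{\al\beta}\pa_\beta f\,Yf-Y^\al G^{\beta\beta'}\pa_\beta f\,\pa_{\beta'}f,\qquad Y=\pa_u+\pa_v=2\pa_t .
\]
Its time component is $\cJ^t=\cJ^u+\cJ^v$, and
\begin{equation}\label{div}
\pa_\al\cJ^\al=2(G^{\al\beta}\pa_\al\pa_\beta f)Yf+2(\pa_\al G^{\al\beta})\pa_\beta f\,Yf-(YG^{\al\beta})\pa_\al f\,\pa_\beta f .
\end{equation}

\begin{lemma}\label{flux}
Let $G=g(\pa\Phi+p)$ on $\cD$, where $|p|\le e^{-\Lambda}$. Then $d\tau$ and $d\tilde u$ are timelike for $G$, with the same orientation as $dt$. Moreover, $\cJ^t\sim|\pa f|^2$ and
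\begin{equation}\label{bulk}
\cJ^\al\pa_\al\tau\ge c\,\mathbf 1_\Sigma\big(v^{-1/2}|\pa f|^2+v^{1/2}|\bp f|^2\big)-C\sqrt v\,e^{-\Lambda}|\pa f|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{guu} and \eqref{Phi1}, we have $|G^{uu}|\le Cv^{-7/4}$. Outside $\Sigma$, we have $G=m+O(e^{-\Lambda})$. Now
\begin{align*}
G(d\tilde u,d\tilde u)&=G^{uu}+\tfrac12v^{-3/2}+\tfrac14v^{-3}G^{vv},\\
G(d\tau,d\tau)&=vq'^2G^{uu}+\tfrac12qq'+\tfrac14v^{-1}q^2G^{vv}.
\end{align*}
The first expression is positive for $v_0$ large. The second is at least $c$ in $\Sigma$, where $q'\ge c$. Outside $\Sigma$ it is at least $cv^{-2}-Cve^{-\Lambda}>0$. The orientation follows from $G(du,dt)>0$ and $G(dv,dt)>0$.

For $G=m$, we have $\cJ^u=f_v^2+f_y^2$ and $\cJ^v=f_u^2+f_y^2$. This gives $\cJ^t\sim|\pa f|^2$, and also \eqref{bulk} outside $\Sigma$. In general,
\[
\cJ^u=2G^{ua}f_af_v-G^{ab}f_af_b+G^{uu}(f_u^2+2f_uf_v)\ge\tfrac12|\bp f|^2-Cv^{-7/4}|\pa f|^2 .
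\]
In $\Sigma$ we have $\tau_v\sim v^{-1/2}$ and $\tau_u-\tau_v\sim v^{1/2}$. So \eqref{bulk} follows there from $\cJ^\al\pa_\al\tau=\tau_v\cJ^t+(\tau_u-\tau_v)\cJ^u$.
\end{proof}

\subsection{Weighted energy estimate for the remainder}

\begin{proposition}\label{remainder}
Let $N\ge5$. For $\e$ small, there is a smooth function $\psi$ on $\{t\ge t_0\}$, supported in $\cD$, such that
\begin{equation}\label{psi}
g^{\al\beta}(\pa\Phi+\pa\psi)\pa_\al\pa_\beta(\Phi+\psi)=(1-\chi_\cD)R\quad\text{on }\cD,
\end{equation}
$|\pa\psi|\le e^{-\Lambda}$, and
\[
\sup_{t\ge t_0}\sum_{|\al|\le N}\|e^{10\Lambda}\pa^\al\pa\psi(t)\|_{L^2(\R\times\T)}\le C\e .
\]
\end{proposition}

\begin{proof}
Let $\bar p$ and $H$ be the products of $\pa\Phi$ and $\pa^2\Phi$ with a cut-off function which equals one near $\cD$ and has compact support in the interior of $\mathcal O$. We solve
\begin{equation}\label{psi2}
g^{\al\beta}(\bar p+\pa\psi)\pa_\al\pa_\beta\psi+\big(g^{\al\beta}(\bar p+\pa\psi)-g^{\al\beta}(\bar p)\big)H_{\al\beta}=-\chi_\cD R
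\end{equation}
backward in $t$, with $\psi=0$ for $t$ large. On $\cD$, this is \eqref{psi}. By the standard local theory \cite[Section 6.4]{H}, a smooth solution exists as long as $|\pa\psi|\le\eta_0$ and $\pa^2\psi$ stays bounded.

Outside $\cD$, \eqref{psi2} is a linear homogeneous equation for $\psi$ with principal part $g(\bar p)$. By Lemma \ref{flux}, the boundary of $\cD$ in $\{t>t_0\}$ is a spacelike future boundary for this metric. So $\psi$ is supported in $\cD$, by Lemma \ref{unique}. We make the bootstrap assumption
\begin{equation}\label{boot}
|\pa^\al\pa\psi|\le e^{-\Lambda}\quad\text{for }|\al|\le N-2 .
\end{equation}

Let $G=g(\pa\Phi+\pa\psi)$. For $0\le j\le N$, we write
\[
|\pa\psi|_j^2=\sum_{|\al|=j}|\pa\pa^\al\psi|^2,\qquad|\bp\psi|_j^2=\sum_{|\al|=j}|\bp\pa^\al\psi|^2,\qquad|\pa\psi|^2_{<j}=\sum_{i<j}|\pa\psi|^2_i .
\]
By \eqref{guu}, $g^{uu}(p)=p_ak^a(p)$ with $k^a$ analytic. So \eqref{Phi1} gives
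\begin{equation}\label{nullest}
\big|\pa\big(g^{uu}(\pa\Phi)\big)\big|+\big|\bp\big(g(\pa\Phi)\big)\big|+\Big|\frac{\pa g^{\al\beta}}{\pa p_u}(\pa\Phi)\,\Phi_{\al\beta}\Big|\le Cv^{-1/2}\nu^{-1}.
\end{equation}

We apply $\pa^\al$, $|\al|=j$, to \eqref{psi2}. Apart from the principal term, the terms which are linear in $\psi$ and contain $j+1$ derivatives of $\psi$ have the form
\[
\pa\big(g^{\beta\beta'}(\pa\Phi)\big)\,\pa_\beta\pa_{\beta'}\pa^{\al'}\psi\quad(|\al'|=j-1),\qquad\frac{\pa g^{\beta\beta'}}{\pa p_\iota}(\pa\Phi)\,\Phi_{\beta\beta'}\,\pa_\iota\pa^\al\psi .
\]
They vanish outside $\Sigma$, and their coefficients are $O(\nu^{-1})$. If $(\beta,\beta')\ne(u,u)$ in the first term, or $\iota\ne u$ in the second, the term contains a derivative $\bp$ of $\psi$. In the remaining cases, \eqref{nullest} applies to the coefficient.

The other linear terms are bounded by $C(v/\nu)^C|\pa\psi|_{<j}$. In a nonlinear term, every factor $\pa^{\al''}\pa\psi$ has $|\al''|\le j$, and all but one have $|\al''|\le(j+1)/2\le N-2$. So \eqref{boot} applies to those factors. Using \eqref{absorb}, we arrive at
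\begin{align*}
|G^{\beta\beta'}\pa_\beta\pa_{\beta'}\pa^\al\psi|\le{}&C\nu^{-1}\mathbf 1_\Sigma\big(v^{-1/2}|\pa\psi|_j+|\bp\psi|_j\big)+Cv^{-2}|\pa\psi|_j\\
&+C(v/\nu)^C|\pa\psi|_{<j}+|\pa^\al(\chi_\cD R)| .
\end{align*}
The last two terms of \eqref{div} have the same structure. Up to $O(v^{-2}|\pa f|^2)$, each product in them either contains $\bp f$ or has a coefficient bounded by \eqref{nullest}.

Let $\cJ_j=\sum_{|\al|=j}\cJ[\pa^\al\psi]$. The Cauchy--Schwarz inequality and \eqref{absorb} yield
\begin{equation}\label{divest}
\begin{split}
|\pa_\beta\cJ_j^\beta|\le{}&C_2\nu^{-1}\mathbf 1_\Sigma\big(v^{-1/2}|\pa\psi|_j^2+v^{1/2}|\bp\psi|_j^2\big)\\
&+Cv^{-2}\big(|\pa\psi|_j^2+e^\Lambda|\pa\psi|^2_{<j}\big)+v^2\sum_{|\al|=j}|\pa^\al(\chi_\cD R)|^2 .
\end{split}
\end{equation}
Choose $K\ge20$ with $cK\ge C_2$, where $c$ is the constant in \eqref{bulk}. Put $K_j=K+N-j$ and
\[
E(t)=\sum_{j=0}^N\int_{\R\times\T}e^{K_j\Lambda}\cJ_j^t\,dx\,dy .
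\]
We have
\[
\pa_\beta\big(e^{K_j\Lambda}\cJ_j^\beta\big)=e^{K_j\Lambda}\big(K_j\nu^{-1}\cJ_j^\beta\pa_\beta\tau+\pa_\beta\cJ_j^\beta\big).
\]
The positive term of \eqref{bulk} absorbs the first term of \eqref{divest}. Its negative term contributes at most $Cv^{-2}e^{K_j\Lambda}|\pa\psi|_j^2$, by \eqref{absorb}. The factor $e^\Lambda$ in \eqref{divest} is harmless, because $K_j+1\le K_i$ for $i<j$. Finally, $\chi_\cD R$ is supported in a fixed interval of $u$ and satisfies \eqref{source}. Since $t\le2v$, integration over $\R\times\T$ gives
\[
E'(t)\ge-Ct^{-2}\big(E(t)+\e^2\big).
\]
As $E$ vanishes for large $t$, Gronwall's inequality shows that $E(t)\le C\e^2$.

The derivatives of $e^\Lambda$ of order at most two are $O(e^{2\Lambda})$, by \eqref{absorb}. Thus the embedding $H^2(\R\times\T)\subset L^\infty$ gives $e^\Lambda|\pa^\al\pa\psi|\le C\e$ for $|\al|\le N-2$. For $\e$ small, this improves \eqref{boot}, and the solution extends down to $t_0$.
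\end{proof}

\subsection{Proof of Theorem \ref{plane}}

The proof is divided into four steps. We may assume that $N\ge5$.

\smallskip
\noindent{\bf Step 1.} Choice of the data.

Let $\chi_1(u)$ be a cut-off function equal to one for $u\le\frac12(u_1+u_2)$ and to zero for $u\ge u_2$. We prescribe at $t=t_0$ the Cauchy data of
\[
F+\chi_1(\Phi-F)+\psi .
\]
On $t=t_0$, the second term is supported in $u_-\le u\le u_2$, where $v$ is bounded. By \eqref{Pest}, it is $O(\e)$ together with its derivatives.

The translation $(t,x)\mapsto(t-t_0,x-t_0)$ preserves $u$ and moves the initial time to zero. On $\cD\cap\{t=t_0\}$, the translated variable satisfies $|x|=2|u|\le2v$. Since $10\Lambda\ge4\sqrt v$, Proposition \ref{remainder} bounds the data of $\psi$ by $C\e$ in $X^N$. For $\psi$ itself we use one integration in $x$. The data are therefore as stated in the theorem. We keep the untranslated coordinates below.

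Let $X=(u,v,y)$, $X_*=(u_*,V,y_*)$ and $\mathcal B=\{|X-X_*|\le4\delta^{1/2}\}$. By \eqref{V}, we have $t\le C\e^{-1/\gamma_0}$ on $\cD\cup\mathcal B$. Suppose that $\phi$ is a $C^2$ solution with our data up to this time.

By \eqref{psi}, $\Phi+\psi$ solves \eqref{eq} on $\cD'$, and it has the same data as $\phi$ there. Their difference satisfies a linear homogeneous equation with principal part $g(\pa\Phi+\pa\psi)$ and bounded first order coefficients. Lemmas \ref{flux} and \ref{unique} give
\begin{equation}\label{agree}
\phi=\Phi+\psi\quad\text{on }\cD' .
\end{equation}

\smallskip
\noindent{\bf Step 2.} The remainder vanishes near $X_*$.

We have $\delta^{1/2}=V^{-15}\ll\rho^3$ and $|\tP_{Ua}|\le1$. So \eqref{gap} and Lemma \ref{CK} imply
\begin{equation}\label{gap2}
\tP_U(U_*-\rho,v,y)<u<\tP_U(U_*+\rho,v,y)\quad\text{for }X\in\mathcal B .
\end{equation}
Thus on $\mathcal B\cap\cD$, the root which defines $\Phi$ lies within $\rho$ of $U_*$. By Lemma \ref{CK}, $R=0$ there. Also $\tilde u<u_1$ on $\mathcal B$, by \eqref{V}.

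Let $X\in\mathcal B$, $|U-U_*|\le\rho$, and $G=g(U,-\tP_v,-\tP_y)$. As in Lemma \ref{flux}, $G(d\tau,d\tau)\ge c$. Since $|d\tau|\le C\sqrt V$ and $|X-X_*|\le4V^{-15}$, the level sets of $\tau\pm|X-X_*|^2$ are spacelike in $\mathcal B$ for all these metrics. We apply Lemma \ref{unique} backward in the region
\[
\tau_*-10\delta+|X-X_*|^2\le\tau\le\tau_*-\delta,
\]
and find that $\psi=0$ there. In particular, $\psi$ vanishes on
\[
\cK=\{\tau\ge\tau_*-3\delta,\ \ \tau+|X-X_*|^2\le\tau_*+\delta\}\subset\mathcal B .
\]
By \eqref{agree}, $\phi=\Phi$ on the bottom layer $\cK\cap\{\tau\le\tau_*-2\delta\}$.

\smallskip
\noindent{\bf Step 3.} Representation of $\phi$ on $\cK$.

We claim that, for every $X\in\cK$, the number $U=\phi_u(X)$ satisfies
\begin{equation}\label{rep}
|U-U_*|\le\rho,\qquad\tP_U(U,v,y)=u,\qquad\phi(X)=uU-\tP(U,v,y).
\end{equation}
This is a closed condition, and it holds on the bottom layer. Let $\cK_r=\cK\cap\{\tau+|X-X_*|^2\le r\}$, and let $r\in[\tau_*-2\delta,\tau_*+\delta]$ be the largest number for which \eqref{rep} holds on $\cK_r$. Differentiating the second relation in $u$, we get
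\begin{equation}\label{simple}
\tP_{UU}(\phi_u,v,y)\,\phi_{uu}=1\quad\text{on }\cK_r .
\end{equation}
So $U=\phi_u$ is a continuous simple root on the compact set $\cK_r$, and $|U-U_*|<\rho$ by \eqref{gap2}.

Suppose that $r<\tau_*+\delta$. The implicit function theorem extends this root smoothly to $\cK_{r'}$ for some $r'>r$. By Lemma \ref{CK}, $uU-\tP$ solves \eqref{eq} on $\cK_{r'}$. It equals $\Phi=\phi$ in the bottom layer, where the root is unique. By Lemma \ref{unique}, it equals $\phi$ on $\cK_{r'}$, which contradicts the choice of $r$. Thus \eqref{rep} and \eqref{simple} hold on all of $\cK$.

\smallskip
\noindent{\bf Step 4.} The contradiction.

Let $z(\xi)$ be the integral curve of $\pa_s$ with $z(0)=z_*$. Along it $U=U_*$. By Lemma \ref{first}, \eqref{mus} and Lemma \ref{CK}, there is $\xi_1$ such that
\[
\tP_{UU}(z(\xi_1))=0,\qquad|\xi_1|\le C\exp(-cV^{3/5}).
\]
Let $X(\xi)=(\tP_U,v,y)(z(\xi))$. Then $X(0)-X_*$ is exponentially small. For $|\xi|\le\delta$ we have $|X'(\xi)|\le CV$ and, by \eqref{taus},
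\[
\tau_*/5\le\frac d{d\xi}\tau(X(\xi))\le2\tau_* .
\]
Hence $\tau(X(\xi_0))=\tau_*-2\delta$ for some $\xi_0\in(-\delta,\xi_1)$. For $\xi_0\le\xi\le\xi_1$ we have $|X(\xi)-X_*|\le CV\delta$, and $X(\xi)\in\cK$.

Both $U_*$ and $\phi_u(X(\xi))$ are roots of $\tP_U=u$ at the point $X(\xi)$. They coincide at $\xi_0$, since the root is unique in $\cD$. The set of $\xi$ where they coincide is closed. It is also open, because the second root is simple by \eqref{simple}. So $\phi_u(X(\xi_1))=U_*$. Then \eqref{simple} contradicts $\tP_{UU}(z(\xi_1))=0$. This proves Theorem \ref{plane}. \qed

\section{Appendix}

\subsection{Domain of dependence}

We have used the following standard fact.

\begin{lemma}\label{unique}
Let $G$ be a smooth Lorentzian matrix field for which $dt$ and $\pa_t$ are timelike. Let $\mathcal R$ be a compact region bounded by finitely many spacelike hypersurfaces. Suppose that $f\in C^2(\mathcal R)$ satisfies $|G^{\al\beta}\pa_\al\pa_\beta f|\le M|\pa f|$ for some $M$. If $f$ and $\pa f$ vanish on the past boundary of $\mathcal R$, or on its future boundary, then $f=0$ in $\mathcal R$. Further boundary pieces on which $f$ and $\pa f$ vanish are allowed.
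\end{lemma}

\begin{proof}
In the first case, \eqref{div} gives $\pa_\al(e^{-M't}\cJ^\al)\le-e^{-M't}|\pa f|^2$ for $M'$ large. The flux through the future boundary is nonnegative, since $Y$ is timelike. The flux through the rest of the boundary is zero. The divergence theorem gives $\pa f=0$, and hence $f=0$. In the second case we use the weight $e^{M't}$.
\end{proof}

\subsection{Exact solution near the singular point}

\begin{proof}[Proof of Lemma \ref{CK}]
We first replace $P$ by an analytic function. Let $k=\lfloor V^{3/5}\rfloor$, and let $W^\sharp$ be the Taylor polynomial of degree $k$ of $W_k$ at $z_*$, in the variables $(U,s,\theta)$. By Proposition \ref{iteration}, near $z_*$ we have
\[
|\pa^\al W_k|/\al!\le Cw\,(Ck^{1/8})^{|\al|}\quad\text{for }|\al|\le k+1 .
\]
Consider the complex polydisc of radius $V^{-1}$ about $z_*$ in these variables. Since $k^{1/8}/V\to0$, each fixed derivative of $W^\sharp$ is $O(w(V))$ there. At its real points, each fixed derivative of $W_k-W^\sharp$ is $O(2^{-k})$, by Taylor's formula. The same is true of $W-W_k$.

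Put $P^\sharp=\bar P+W^\sharp$, $\rho_0=V^{-3}$ and $Z=(z-z_*)/\rho_0$, where $z=(U,v,y)$. The unit polydisc in $Z$ is mapped into the polydisc above. There the third derivatives of $P^\sharp$ in $z$ are $O(V^{1+2\kappa})$. Moreover, $P^\sharp_{UU}(z_*)$ is exponentially small, because $\mu(z_*)=0$. Hence $P^\sharp_v$, $P^\sharp_y$ and all second derivatives of $P^\sharp$ tend to zero as $\e\to0$, uniformly on the unit polydisc.

The function $R^\sharp=\cE[P^\sharp]$ is holomorphic and bounded by $C$ on this polydisc. At real points it is $O(\exp(-cV^{3/5}))$, by \eqref{Pest}. We apply the two constants theorem in one variable at a time. With a smaller $c$, this gives
\[
|R^\sharp|\le\eta:=\exp(-cV^{3/5})\quad\text{for }|Z|\le\tfrac12 .
\]

Next, for a complex parameter $|\zeta|\le1$, we consider the equation
\begin{equation}\label{CKeq}
\cE\big[P^\sharp+\rho_0^2\,\Psi(Z,\zeta)\big]=(1-\zeta/\eta)R^\sharp .
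\end{equation}
Take the coordinates $Z_1=Z_U+Z_v$, $Z_2=Z_U-Z_v$, $Z_3=Z_y$. The derivative $\pa_1^2\Psi$ enters the Hessian through a matrix of rank one. The part of \eqref{E} which is quadratic in the Hessian consists of $2\times2$ minors. So the left-hand side of \eqref{CKeq} is affine in $\pa_1^2\Psi$. Its coefficient is $-2g^{uv}=-1$, up to an error bounded by a constant times the size of the remaining second derivatives. Thus \eqref{CKeq} takes the form
\[
\pa_1^2\Psi=\mathcal G\big(Z,\zeta,\pa\Psi,\pa_2\pa\Psi,\pa_3\pa\Psi\big).
\]
Since $|R^\sharp/\eta|\le1$, the function $\mathcal G$ is holomorphic and bounded on a polydisc about the origin. Both the radius and the bound are independent of $\e$.

We regard $\zeta$ as one more independent variable and impose $\Psi=\pa_1\Psi=0$ on $Z_1=0$. The Cauchy--Kovalevskaya theorem, proved by majorants, gives a holomorphic solution with $|\Psi|\le C$ for $|Z|+|\zeta|\le c$. Here $c$ and $C$ depend only on the radius and the bound for $\mathcal G$. The solution is real at real points. It vanishes for $\zeta=0$, by uniqueness. The Schwarz lemma now yields $|\Psi(Z,\eta)|\le C\eta$ for $|Z|\le c/2$.

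By \eqref{CKeq}, the function $P^e=P^\sharp+\rho_0^2\Psi(\cdot,\eta)$ satisfies $\cE[P^e]=0$. Since $\rho\ll\rho_0$, the Cauchy estimates show that each derivative of $P^e-P$ is $O(\exp(-cV^{3/5}))$ for $|z-z_*|\le4\rho$. It remains to take
\[
\tP=P+\chi\big(|z-z_*|/(2\rho)\big)(P^e-P).\qedhere
\]
\end{proof}

\end{document}
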